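# Precise and Sample Path Large Deviations for the Number of Diophantine Approximations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we determine the large deviations of the number of integer solutions to $|Aq+p|^m|q|^n<c$ with $1<|q|^n\le e^T$, where $A$ is a uniformly distributed $m\times n$ matrix and $d=m+n\ge3$. Our main formula holds uniformly in the size of the deviation. It adds to the Gaussian tail $d-1$ explicit heavy-tailed terms, one for each possible rank of an unusually dense sublattice. It also identifies the moments that converge in the central limit theorem of Dolgopyat–Fayad–Vinogradov and Björklund–Gorodnik. The proof combines an exact tail computation on the space of lattices with a coupling to independent blocks. The same tools give sample path large deviations of every order: events that require $j$ bursts of solutions have probabilities on the scale $T^{-j(d-1)}$.

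## 1 Introduction

A recurring theme of metric number theory is that the rational approximations of a random matrix at different heights behave almost independently. The Khintchine–Groshev theorem is then a Borel–Cantelli lemma, and Schmidt's counting theorem [20] is a law of large numbers. This paper concerns the following counting function.

**Definition 1.1 (Counting Function).** Fix $m,n\ge1$ with $d=m+n\ge3$, norms $|\cdot|$ on $\mathbb R^m$ and $\mathbb R^n$, and $c>0$. For $A$ uniformly distributed on $[0,1)^{m\times n}$, let
$$N(T)=\#\big\{(p,q)\in\mathbb Z^m\times\mathbb Z^n:\ |Aq+p|^m|q|^n<c,\ \ 1<|q|^n\le e^T\big\}.$$
We call this the *full count*. The *primitive count* keeps only those $(p,q)$ whose $d$ coordinates have no common factor. We treat both counts together.

For the full count, Schmidt proved that $N(T)\sim\lambda T$ almost surely, for an explicit $\lambda$. Dolgopyat, Fayad and Vinogradov [6] proved that $(N(T)-\lambda T)/\sqrt T$ is asymptotically normal. Björklund and Gorodnik [3] extended this to weighted inequalities, and suggested that further probabilistic limit laws may hold [3, §1.1]. Recent work gives central limit theorems or invariance principles for inhomogeneous [1, 13] and multiplicative [2] approximation. See also [11] for large deviations in homogeneous dynamics. To our knowledge, two basic questions have remained unanswered.

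- *How likely is a matrix to have too many approximations?* No asymptotic formula was available for $\mathbf P(N(T)>(\lambda+x)T)$, the probability that Schmidt's law fails. Neither the range of the normal approximation nor the set of convergent moments was known.
- *How does an excess arise?* The multiples of one very good approximation produce an excess. It was not known whether this is the main mechanism, or how several bursts of solutions combine along the path $T\mapsto N(T)$.

We answer both questions, in three steps.

The first step computes the tail of the count over a range of heights that is short compared with the excess. An excess of size $y$ comes from a single sublattice of covolume of order $1/y$, in a lattice attached to $A$ by a diagonal flow. Sublattices of all ranks $k=1,\dots,d-1$ occur on the same probability scale $y^{-d}$. This sharpens the $L^p$ bounds for $p<d$ used in [7, 3] to an exact tail.

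The second step shows that counts over separated ranges of heights are independent, up to an error in total variation smaller than every power of $T$. We obtain this from Kazhdan's spectral argument for $\mathrm{SL}_2\ltimes\mathbb R^2$ [9], an averaging estimate in the style of Powers [17], and Margulis' thickening method (see [12]).

The third step merges the solutions in each range into one jump and separates large jumps from small ones. Here we use the classical truncation method for independent sums [16] and the large-jump approximation of Rhee, Blanchet and Zwart [18]. We also collapse clusters into single jumps in the $M_1$ metric, as Blanchet, Laeven, Wang and Zwart [4] do for Hawkes processes.

The outcome is Theorem 3.1: uniformly in $y\ge\sqrt T$,
$$\mathbf P\big(N(T)-\lambda T>y\big)=(1+o(1))\,\bar\Phi\Big(\frac y{\sigma\sqrt T}\Big)+y^{-d}\Big(\sum_{k=1}^{d-1}\kappa_k\,(T-\tau_k\log y)_++o(T)\Big).$$
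Here $\bar\Phi$ is the standard normal tail, $\tau_k=\max\{n/k,\ m/(d-k)\}$, and $\kappa_k$ is an explicit integral over a Grassmannian.

We highlight three points.

1. For $y$ polynomial in $T$, the formula has the shape of Nagaev's theorem for independent sums [16]. For the big-jump zone of stationary sequences, see [14]. The corrections $\tau_k\log y$ are arithmetic and have no analogue in those settings.
2. Removing multiples of good approximations does not remove the heavy tail. For the primitive count $\kappa_1$ vanishes, but the other $\kappa_k$ are positive.
3. Theorem 3.3 extends the result to path events that require any fixed number of bursts.

Section 2 collects the facts we need about random lattices. Section 3 states the results and deduces Theorem 3.1 from three propositions, which are proved in Appendices A–C. Appendix D proves the sample path theorem, Appendix E gives two examples, and Appendix F displays the logical dependencies.

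## 2 Preliminaries

The letters $C$ and $c_0$ denote positive constants that may change from line to line. They may depend on the data in Definition 1.1. A quantity is *negligible* if it is $O(T^{-K})$ for every $K$. We write $x_+=\max\{x,0\}$.

### 2.1 Counting in Random Lattices

Let $G=\mathrm{SL}_d(\mathbb R)$, let $X$ be the space of unimodular lattices in $\mathbb R^d$, and let $\mu$ be its $G$-invariant probability measure. For $x=(x',x'')\in\mathbb R^m\times\mathbb R^n$ and an interval $I$, put
$$F(x)=|x'|^m|x''|^n,\qquad \Omega_c(I)=\{x:\ F(x)<c,\ \log|x''|^n\in I\}.$$
If $\omega'$ and $\omega''$ are the volumes of the two unit balls, then $\operatorname{vol}\Omega_c(I)=c\,\omega'\omega''|I|$.

Let $S^c(I)(\Lambda)$ be the number of points of $\Lambda$ in $\Omega_c(I)$. In the primitive case, count only primitive points. We usually omit $c$, and write
$$Z_s=S((s-1,s]),\qquad S_\ell=Z_1+\dots+Z_\ell .$$
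With $g_t=\operatorname{diag}(e^{t/m}I_m,e^{-t/n}I_n)$, we have $Z_s=Z_0\circ g_s$. Hence $(Z_s)_{s\in\mathbb Z}$ is stationary under $\mu$.

Put $\Lambda_A=\{(Aq+p,q):(p,q)\in\mathbb Z^d\}$ and $N(I)=S(I)(\Lambda_A)$, so that $N(T)=N((0,T])$.

For the full count, set $\theta_k=1$ for all $k$. For the primitive count, set $\theta_1=0$ and $\theta_k=1/\zeta(k)$ for $k\ge2$. Define
$$\lambda=\theta_d\,c\,\omega'\omega'',\qquad 
\sigma^2=\begin{cases}2\lambda\big(2\zeta(d-1)/\zeta(d)-1\big)&\text{(full count)},\\ 2\lambda&\text{(primitive count)}.\end{cases}$$
The formulas of Siegel [22] and Rogers [19] give
$$\mathbf E_\mu S_\ell=\lambda\ell,\qquad \operatorname{Var}_\mu S_\ell=\sigma^2\ell+O(1).\tag{2.1}$$
Indeed, for the symmetric set $B=\Omega((0,\ell])$, Rogers' formula gives the variance $2\operatorname{vol}(B)/\zeta(d)$ in the primitive case. In the full case it gives
$$2\sum_{\substack{i,j\ge1\\ \gcd(i,j)=1}}\operatorname{vol}(i^{-1}B\cap j^{-1}B)=2\lambda\sum_{\substack{i,j\ge1\\ \gcd(i,j)=1}}\frac{(\ell-n|\log(i/j)|)_+}{\max\{i,j\}^d},$$
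and $\sum_{i,j}|\log(i/j)|\max\{i,j\}^{-d}$ converges because $d\ge3$.

### 2.2 Sublattices of a Random Lattice

A sublattice $L\subset\Lambda$ is *primitive* if $L=\Lambda\cap\operatorname{span}L$. Let $\det L$ be its Euclidean covolume in its span. Let $\alpha(\Lambda)$ be the maximum of $1/\det L$ over nonzero primitive sublattices. By [21, Lemma 2] (see also [7, Lemma 3.1]), there is a constant $C_0$ with
$$Z_0\le C_0\,\alpha .\tag{2.2}$$

Fix $1\le k\le d-1$. Let $dV$ be the rotation-invariant probability measure on the Grassmannian $\mathrm{Gr}_k$ of $k$-planes. Let $J(g,V)$ be the factor by which $g$ multiplies $k$-volume on $V$. The group $G$ acts transitively on $\mathrm{Gr}_k\times(0,\infty)$ by $g(V,r)=(gV,rJ(g,V))$, and this action preserves $dV\,d(r^d)$.

Let $G_k$ be the group of block upper triangular matrices with diagonal blocks in $\mathrm{SL}_k(\mathbb R)$ and $\mathrm{SL}_{d-k}(\mathbb R)$. If $g(\mathbb R^k,1)=(V,r)$, let $\mu_{V,r}$ be the image under $g$ of the invariant probability measure on $G_k\mathbb Z^d$. This measure does not depend on the choice of $g$, and $g_*\mu_{V,r}=\mu_{g(V,r)}$ for all $g\in G$. It is carried by lattices with $\det(\Lambda\cap V)=r$.

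The Siegel–Weil unfolding formula states that, for measurable $f\ge0$,
$$\int_X\sum_{\substack{L\subset\Lambda\text{ primitive}\\ \operatorname{rank}L=k}}f(\Lambda,\det L)\,d\mu=\gamma_k\int_{\mathrm{Gr}_k}\int_0^\infty\!\int_X f(\Lambda,r)\,d\mu_{V,r}\,d(r^d)\,dV.\tag{2.3}$$
The constant is given in [23] and [10, Theorem 3]:
$$\gamma_k=\frac1d\binom dk\prod_{i=1}^k\frac{\mathsf V_{d-i+1}\,\zeta(i)}{\mathsf V_i\,\zeta(d-i+1)}.$$
Here $\mathsf V_i$ is the volume of the Euclidean unit ball in $\mathbb R^i$, and $\zeta(1)$ is read as $1$. From (2.2), (2.3) and a union bound, for all $u>0$,
$$\mu(\alpha>u)\le Cu^{-d},\qquad \mu(S_\ell>u)\le C\ell^{d+1}u^{-d}.\tag{2.4}$$

For $\varphi\in C_c(X)$ we have, uniformly in $V$,
$$\lim_{r\to\infty}\int\varphi\,d\mu_{V,r}=\int\varphi\,d\mu,\qquad \lim_{r\to0}\int\varphi\,d\mu_{V,r}=0.\tag{2.5}$$
The first limit is the equidistribution of expanding horospheres [12, Proposition 2.2.1]. That result applies because $\mu_{\mathbb R^k,1}$ is invariant under the horospherical subgroup expanded by $\operatorname{diag}(r^{1/k}I_k,r^{-1/(d-k)}I_{d-k})$. Uniformity follows from compactness of $\mathrm{SO}(d)$. The second limit holds because $\alpha$ is bounded on compact sets.

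We now define the constants of the main theorem. Put
$$v_s(V)=\operatorname{vol}_k\big(V\cap\Omega((s-1,s])\big),\qquad v=\sum_{s\in\mathbb Z}v_s,$$
$$\kappa_k=\gamma_k\theta_k^d\int_{\mathrm{Gr}_k}v_0\,v^{d-1}\,dV,\qquad \kappa=\sum_{k=1}^{d-1}\kappa_k,\qquad \tau_k=\max\Big\{\frac nk,\frac m{d-k}\Big\}\ge1.$$
Clearly $\kappa_k>0$ whenever $\theta_k>0$. Finiteness is part of Proposition 3.5.

For almost every $V$, the Plücker vector of $V$ has a nonzero component in every eigenspace of $\wedge^kg_1$. For such $V$,
$$J(g_{-s},V)\asymp_V e^{s/\tau_k}\qquad(s\ge0),\tag{2.6}$$
and $J(g_s,V)$ also grows exponentially as $s\to+\infty$. Since $v_s(V)=v_0(g_sV)/J(g_s,V)$ and $v_0$ is bounded, $v$ is finite almost everywhere.

Finally,
$$\int v_0v^{d-1}\,dV=\iint\frac{v_0}{v}\,\mathbb 1\{v>r\}\,d(r^d)\,dV.\tag{2.7}$$
Both the measure and the ratio $v/r$ are $g_t$-invariant. So the window $(-1,0]$ defining $v_0$ can be translated without changing the integral. Since $\Omega_c(I)=c^{1/d}\,\Omega_1(I-\frac nd\log c)$, it follows that
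$$\kappa_k(c)=c^k\kappa_k(1).\tag{2.8}$$

## 3 Large Deviations

Section 3.1 treats $N(T)$ at a single height, and Section 3.2 treats its sample path. Section 3.3 proves the main theorem from three propositions, whose proofs are in the Appendix.

### 3.1 Tail Asymptotics

**Theorem 3.1.** *Write $Y=\max\{y,\sqrt T\}$. As $T\to\infty$, uniformly in $y\ge0$,*
$$\mathbf P\big(N(T)-\lambda T>y\big)=(1+o(1))\,\bar\Phi\Big(\frac y{\sigma\sqrt T}\Big)+Y^{-d}\Big(\sum_{k=1}^{d-1}\kappa_k(T-\tau_k\log Y)_++o(T)\Big),\tag{3.1}$$
$$\mathbf P\big(N(T)-\lambda T<-y\big)=(1+o(1))\,\bar\Phi\Big(\frac y{\sigma\sqrt T}\Big)+o(TY^{-d}).\tag{3.2}$$
*In particular, $\mathbf P(N(T)>(\lambda+x)T)\sim\kappa\,x^{-d}\,T^{1-d}$ for every $x>0$.*

**Corollary 3.2.** *Let $\mathcal N$ be a standard normal variable. For $0<p<d$,*
$$\mathbf E|N(T)-\lambda T|^p\sim\sigma^p\,\mathbf E|\mathcal N|^p\,T^{p/2}.$$
*At the critical order,*
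$$\mathbf E|N(T)-\lambda T|^d\sim\sigma^d\,\mathbf E|\mathcal N|^d\,T^{d/2}+\frac d2\,T^2\sum_{k=1}^{d-1}\frac{\kappa_k}{\tau_k}.$$
*For $p>d$ the moment grows exponentially in $T$. Thus the $p$-th absolute moment in the central limit theorem converges to its Gaussian value if and only if $p<d$ or $p=d\ge5$.*

*Proof.* We always have $|N(T)-\lambda T|\le Ce^T$. Integrate (3.1) and (3.2) against $py^{p-1}dy$ over $[0,Ce^T]$. For $p<d$, the non-Gaussian terms contribute $O(T^{1+(p-d)/2})=o(T^{p/2})$. For $p=d$, use
$$\int_{\sqrt T}^{Ce^T}(T-\tau_k\log y)_+\frac{dy}y\sim \frac{T^2}{2\tau_k}.$$
For $p>d$, apply (3.1) at $y=e^{\varepsilon T}$ with $\varepsilon$ small. ∎

**Remark 1 (Interpretation of (3.1)).** The normal approximation of the upper tail holds for $y\le(1-\varepsilon)\sigma\sqrt{(d-2)T\log T}$. It fails at $y=(1+\varepsilon)\sigma\sqrt{(d-2)T\log T}$.

The $k$-th summand in (3.1) comes from times $s\le T$ at which $g_s\Lambda_A$ has a rank-$k$ sublattice of covolume of order $1/y$. By (2.6), such a sublattice needs time $\tau_k\log y$ to form. This explains the factor $(T-\tau_k\log y)_+$. For pairs of real numbers, with the Euclidean norm and $c=1$, rank two accounts for about $98\%$ of $\kappa$ (Example 1).

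**Remark 2 (Weighted Inequalities).** The central limit theorem of [3] does not depend on the weights in the inequalities. Large deviations do: Example 2 shows that the exponent $d$ in (3.1) can be wrong for unequal weights.

### 3.2 Sample Path Large Deviations

Let $\mathbb D$ be the space of real càdlàg functions on $[0,1]$, with the Skorokhod $M_1$ metric $d_{M_1}$. This metric is the infimum of the uniform distances between order-preserving parametrizations of the two completed graphs. It is bounded by the uniform metric.

Put $\bar N_T(t)=N(tT)/T$. For $w\in[0,\infty)^j$ and $\mathbf t\in(0,1]^j$, define
$$\xi_{w,\mathbf t}(t)=\lambda t+\sum_{i=1}^jw_i\mathbb 1\{t\ge t_i\}.$$
Let $\mathbb D_j$ be the set of all such paths, so that $\mathbb D_0$ consists of the line $\lambda t$. For $j\ge1$, define
$$\mathbf C_j(B)=\frac{(d\kappa)^j}{j!}\int_{(0,\infty)^j\times(0,1)^j}\mathbb 1\{\xi_{w,\mathbf t}\in B\}\prod_{i=1}^j\frac{dw_i\,dt_i}{w_i^{d+1}}.$$

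**Theorem 3.3.** *Let $j\ge1$, and let $B\subset\mathbb D$ be a Borel set at positive distance from $\mathbb D_{j-1}$. Denote its interior and closure by $B^\circ$ and $B^-$. Then*
$$\mathbf C_j(B^\circ)\le\liminf_{T\to\infty}\frac{\mathbf P(\bar N_T\in B)}{T^{-j(d-1)}}\le\limsup_{T\to\infty}\frac{\mathbf P(\bar N_T\in B)}{T^{-j(d-1)}}\le\mathbf C_j(B^-)<\infty.$$

The proof is in Appendix D.

### 3.3 Proof of Theorem 3.1

Set
$$\Delta=\lceil\log^2T\rceil,\qquad \ell_T=\lceil e^{\sqrt{\log T}}\rceil,\qquad b=\Delta+\ell_T,\qquad M=\lfloor T/b\rfloor .$$
The $i$-th *period* $((i-1)b,ib]$ consists of a *gap* $\mathcal G_i$ of length $\Delta$, followed by a *block* $\mathcal B_i$ of length $\ell_T$. Note that $b=T^{o(1)}$, while $b$ outgrows every power of $\log T$.

The first proposition decouples separated ranges of heights.

**Proposition 3.4.**

*(i) The law of $(N(\mathcal B_i))_{1\le i\le M}$ is at negligible total variation distance from that of independent copies of $S_{\ell_T}$ under $\mu$. The same holds for $(N(\mathcal G_i))_{2\le i\le M}$ and $S_\Delta$.*

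*(ii) Fix $j$. Let $I_1,\dots,I_j\subset(0,\infty)$ be intervals with integer endpoints and mutual distances at least $\Delta$. Uniformly in these intervals and in $a_1,\dots,a_j>0$,*
$$\mathbf P\big(N(I_i)>a_i\ \ \forall i\le j\big)\le C\prod_{i=1}^j\mu\big(S^{2c}_{|I_i|+2}>a_i\big)+\text{negligible}.$$

The second gives the tail over a range of heights that is short compared with the excess.

**Proposition 3.5.** *We have $\kappa<\infty$, and:*

*(i) $\mu(S_\ell>y)\sim\kappa\,\ell\,y^{-d}$ as $\ell\to\infty$, uniformly in $y\ge\ell^5$;*

*(ii) $\mathbf P(N(T)>y)=y^{-d}\big(\sum_k\kappa_k(T-\tau_k\log y)_++o(T)\big)$ as $T\to\infty$, uniformly in $y\ge T^6$.*

The third concerns independent variables.

**Proposition 3.6.** *Let $l\in\{\Delta,\ell_T\}$, and let $\xi_1,\dots,\xi_M$ be independent copies of $S_l$ under $\mu$.*

*(i) For large $T$ and $t\ge H\ge\sqrt T/\log^6T$,*
$$\mathbf P\Big(\max_{k\le M}\Big|\sum_{i\le k}\big(\xi_i\mathbb 1\{\xi_i\le H\}-\lambda l\big)\Big|>t\Big)\le2\exp\Big(-c_0\min\Big\{\frac{t^2}{Ml},\frac tH\Big\}\Big).$$

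*(ii) Let $l=\ell_T$ and $\Sigma=\sum_i(\xi_i-\lambda l)$. Then $\Sigma/(\sigma\sqrt T)$ is asymptotically standard normal. Uniformly in $\sqrt T/2\le y\le2T^6$,*
$$\mathbf P(\Sigma>y)\sim\bar\Phi\Big(\frac y{\sigma\sqrt T}\Big)+\kappa Ty^{-d},\qquad \mathbf P(\Sigma<-y)=(1+o(1))\,\bar\Phi\Big(\frac y{\sigma\sqrt T}\Big)+\text{negligible}.$$

*Proof of Theorem 3.1.* Suppose first that $y\ge T^6$. The event in (3.2) is then empty, and the Gaussian term is $o(Ty^{-d})$. Formula (3.1) follows from Proposition 3.5(ii), applied at $y+\lambda T\sim y$.

Now let $y\le T^6$. The sum in (3.1) is then $(1+o(1))\kappa T$, and every negligible quantity is $o(TY^{-d})$. Put $t=Y/\log^2T$ and $H=t/\log^2T$.

By (2.4), the probability that one of $M$ copies of $S_\Delta$ exceeds $H$ is $O(M\Delta^{d+1}H^{-d})=o(TY^{-d})$. Propositions 3.4(i) and 3.6(i) therefore give
$$\mathbf P\Big(\Big|\sum_{i=2}^M\big(N(\mathcal G_i)-\lambda\Delta\big)\Big|>t\Big)=o(TY^{-d}).$$
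By Proposition 3.4(ii) and (2.4), each of $N(\mathcal G_1)$ and $N((Mb,T])$ exceeds $t$ with probability $o(TY^{-d})$. Since $\lambda b\le t$, we obtain
$$\mathbf P\Big(\Big|N(T)-\lambda T-\sum_{i=1}^M\big(N(\mathcal B_i)-\lambda\ell_T\big)\Big|>3t\Big)=o(TY^{-d}).$$
By Proposition 3.4(i), the sum over blocks may be replaced by $\Sigma$.

For $y\le\sqrt T$, both claims now follow from the asymptotic normality of $\Sigma$. For $y\ge\sqrt T$, apply Proposition 3.6(ii) at $y\pm3t=y(1+O(\log^{-2}T))$. This shift changes $Ty^{-d}$ by a factor $1+o(1)$. It changes the Gaussian term by a factor $1+o(1)$ when $y\le\sqrt T\log^{3/4}T$. For larger $y$, the Gaussian term is negligible both before and after the shift. ∎

## Appendix A. Decorrelation and Coupling

### A.1 Decorrelation under $\mu$

Let $\beta=1/m+1/n$ and $\eta=\beta/8$, and let $E_{ij}$ denote the matrix units. For $t\in\mathbb R$ and an integer $R\ge1$, define
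$$u_i^+=I+3ie^{-\beta t}E_{1d},\qquad u_i^-=I+3ie^{\beta t}E_{d1},\qquad \mathcal A^\pm f=\frac1R\sum_{i=1}^Rf\circ u_i^\pm .$$

**Lemma A.1.** *For real $f,f'\in L^2(\mu)$,*
$$\Big|\int\mathcal A^+f\cdot\mathcal A^-f'\,d\mu-\int f\,d\mu\int f'\,d\mu\Big|\le2R^{-1/2}\|f\|_2\|f'\|_2 .$$

*Proof.* Conjugating by $g_t$, we may assume $t=0$. We may also work in the space $L^2_0$ of functions with mean zero.

Since $d\ge3$, the matrices $I+x_1E_{12}+x_2E_{d2}$ form a copy of $\mathbb R^2$ that is normalized by the $u_i^\pm$. Let $\Pi$ be its projection-valued spectral measure on $L_0^2$. By Moore's ergodicity theorem [15], $\Pi(\{0\})=0$.

On the dual plane, conjugation by $u_i^+$ shifts the slope $z_2/z_1$ by $3i$, and conjugation by $u_i^-$ shifts $z_1/z_2$ by $3i$, up to a common sign. Put
$$D^+=\{z\ne0:|z_2|\le|z_1|\},\qquad D^-=\{z:|z_1|<|z_2|\}.$$
For each sign, the $R$ images of $D^\pm$ under the inverses of the $u_i^\pm$ are pairwise disjoint. Hence $(\mathcal A^\pm)^*\Pi(D^\pm)f$ is an average of $R$ orthogonal vectors, and $\|(\mathcal A^\pm)^*\Pi(D^\pm)\|\le R^{-1/2}$.

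Since $\Pi(D^+)+\Pi(D^-)$ is the identity, inserting it between the two factors gives $\|(\mathcal A^+)^*\mathcal A^-\|\le2R^{-1/2}$. ∎

**Lemma A.2.** *Let $D\ge0$ be an integer, and let $E'\in\sigma(Z_s:s\ge D)$.*

*(a) If $E\in\sigma(Z_s:s\le0)$, then $|\mu(E\cap E')-\mu(E)\mu(E')|\le Ce^{-\eta D}$.*

*(b) If $|\varphi|\le K$ and $|\varphi\circ h-\varphi|\le K\|h-I\|$ for all $h\in G$, then $\big|\int_{E'}\varphi\,d\mu-\mu(E')\int\varphi\,d\mu\big|\le CKe^{-\eta D}$.*

*(c) For $a,a'>0$, $\ \mu(Z_0>a,\ Z_D>a')\le C(aa')^{-d}+Ce^{-\eta D}(aa')^{-d/2}$.*

*Proof.* Take $t=D/2$ and $R=\lceil e^{2\eta D}\rceil$. For $i\le R$,
$$\begin{aligned}\|g_su_i^+g_{-s}-I\|&\le6e^{-2\eta D}e^{\beta s}&&(s\le0),\\ \|g_su_i^-g_{-s}-I\|&\le6e^{-2\eta D}e^{-\beta(s-D)}&&(s\ge D).\end{aligned}\tag{A.1}$$

Let $\Omega_0=\Omega((-1,0])$, and let $\varepsilon=\|h-I\|$ be small. On $\Omega_0\triangle h^{-1}\Omega_0$, either $F$ is within $C\varepsilon$ of $c$, or $\log|x''|^n$ is within $C\varepsilon$ of $\{-1,0\}$. This symmetric difference therefore has volume $O(\varepsilon)$. Siegel's formula gives
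$$\mu(Z_0\circ h\ne Z_0)\le C\|h-I\|,$$
a bound that is trivial when $h$ is far from $I$.

Summing over $s$ and using (A.1), we find that $\|\mathcal A^+\mathbb 1_E-\mathbb 1_E\|_1$ and $\|\mathcal A^-\mathbb 1_{E'}-\mathbb 1_{E'}\|_1$ are $O(e^{-2\eta D})$. Also $\|\mathcal A^+\varphi-\varphi\|_\infty\le6Ke^{-2\eta D}$. Lemma A.1 now gives (a) and (b).

For (c), take $f=\mathbb 1\{\alpha>a/C\}$ and $f'=\mathbb 1\{\alpha\circ g_D>a'/C\}$ with $C$ large. Bounded elements of $G$ change $\alpha$ by bounded factors. So (2.2) and (A.1) give $\mathbb 1\{Z_0>a\}\le\mathcal A^+f$ and $\mathbb 1\{Z_D>a'\}\le\mathcal A^-f'$. Apply Lemma A.1 and (2.4). ∎

### A.2 Proof of Proposition 3.4

Let $Q<G$ consist of the maps $(x',x'')\mapsto(h_1x',\,h_2x'+h_3x'')$. The map $A\mapsto\Lambda_A$ embeds a compact torus in $X$, and the $Q$-orbits are transverse to this torus and of complementary dimension. Hence $(h,A)\mapsto h\Lambda_A$ is a diffeomorphism onto an open set when $h$ ranges over a small neighbourhood of the identity in $Q$.

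For small $\varepsilon$, let $h=\exp(\varepsilon\Xi)$, where $\Xi$ is independent of $A$ and has a fixed smooth, compactly supported density on the Lie algebra of $Q$. Then $h\Lambda_A$ has a smooth, compactly supported density $\varphi_\varepsilon$ with respect to $\mu$. This density satisfies the hypothesis of Lemma A.2(b) with $K=C\varepsilon^{-d^2}$.

On $\Omega_{2c}((-2,\infty))$ we have $|x'|\le C|x''|$. So on this set $h^{\pm1}$ changes both $F(x)$ and $|x''|^n$ by factors $1+O(\varepsilon)$. For an interval $I\subset(0,\infty)$, let $I^+$ and $I^-$ be obtained by lengthening and shortening $I$ by $1$ at each end. With $c_\pm=c(1\pm C\varepsilon)$, we get
$$S^{c_-}(I^-)(h\Lambda_A)\le N(I)\le S^{c_+}(I^+)(h\Lambda_A).\tag{A.2}$$

*Proof of (ii).* Fix a small $\varepsilon$. By (A.2) and the boundedness of $\varphi_\varepsilon$, the probability is at most $C\mu(S^{2c}(I_i^+)>a_i\ \forall i)$. Now apply Lemma A.2(a) $j-1$ times, with $2c$ in place of $c$.

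*Proof of (i).* Take $\varepsilon=e^{-\eta\Delta/(2d^2)}$, and let $s>\Delta$. If $Z_s(h\Lambda_A)\ne Z_s(\Lambda_A)$, then $\Lambda_A$ has a point $x=(Aq+p,q)$ in $\Omega_{2c}((s-2,s+1])$ for which either $|F(x)-c|\le C\varepsilon$, or $\log|q|^n$ is within $C\varepsilon$ of $\{s-1,s\}$.

For $q\ne0$, the vector $Aq$ is uniform modulo $\mathbb Z^m$. So the expected number of $p$ with $F(x)$ in a given interval of length $a$ is at most $\omega'a/|q|^n$. Moreover $\#\{q:|q|\le\rho\}=\omega''\rho^n+O(\rho^{n-1})$. Summing over $q$ gives
$$\mathbf P\big(Z_s(h\Lambda_A)\ne Z_s(\Lambda_A)\big)\le C(\varepsilon+e^{-s/n}).$$
The sum over $\Delta<s\le T$ is negligible. By Lemma A.2(b), the law of $(Z_s(\Lambda_A))_{\Delta<s\le T}$ is thus at negligible total variation distance from the law of the same variables under $\mu$.

Under $\mu$, truncate each block count at $K'=\lceil e^{\eta\Delta/2}\rceil$. This changes the vector of counts with probability at most $\lambda T/K'$. Apply Lemma A.2(a) to each of the $K'+1$ values of a truncated count. This shows that the count is independent of its predecessors up to a total variation error $CK'e^{-\eta\Delta}$. The sum of the $M$ errors is negligible. The same argument applies to the gaps. ∎

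## Appendix B. Tail Asymptotics over Short Ranges of Heights

In this appendix $\ell\to\infty$ and $y\ge\ell^5$. We begin with an anti-clustering estimate, of the kind used as a hypothesis in [5, 14].

**Lemma B.1.**

*(a) For $u>0$ and $R\ge0$,*
$$\mu\Big(Z_0>u,\ \sum_{R<|j|\le\ell}Z_j>u\Big)\le Cu^{-d}\big(e^{-\eta R/2}+\ell^{2d+1}u^{-d}\big).$$

*(b) Put $S_\ell^{\le}=\sum_{s=1}^\ell Z_s\mathbb 1\{Z_s\le\delta y\}$. For each $\varepsilon>0$,*
$$\lim_{\delta\to0}\ \limsup_{\ell\to\infty}\ \sup_{y\ge\ell^5}\ \frac{y^d}\ell\,\mu(S_\ell^\le>\varepsilon y)=0.$$

*(c) $\mu(S_\ell>y)=O(\ell y^{-d})$.*

*Proof.* On the event in (a), we have $Z_j>u/(4j^2)$ for some $j$ with $R<|j|\le\ell$. Sum Lemma A.2(c) over these $j$.

For (b), assume $\delta\le\varepsilon/16$ and $S_\ell^\le>\varepsilon y$. The largest term of $S_\ell^\le$ lies in $(u,2u]$ for some $u=\varepsilon y2^{-i}$ with $\varepsilon/\delta<2^i<2\ell$. The terms within distance $2^{i-3}$ of it sum to at most $(2^{i-1}+2)u$. The remaining terms therefore sum to more than $u$. By (a),
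$$\mu(S^\le_\ell>\varepsilon y)\le C\ell(\varepsilon y)^{-d}\sum_{2^i>\varepsilon/\delta}2^{id}e^{-\eta2^{i-4}}+C\ell^{4d+2}(\varepsilon y)^{-2d}.$$
The last term is $o(\ell y^{-d})$, which proves (b).

Part (c) follows from (b) and (2.4), since $\mu(S_\ell>y)\le\ell\,\mu(Z_0>\delta y)+\mu(S_\ell^\le>y)$. ∎

Next, we compute the contribution of a bounded window of heights. Fix an integer $R$ and $\delta,a>0$. With the convention $0/0=0$, put
$$W=\sum_{|j|\le R}Z_j,\qquad \Psi_a=\frac{Z_0}W\,\mathbb 1\{Z_0>\delta y,\ W>ay\},$$
$$w=\sum_{|j|\le R}v_j,\qquad K_k(R,\delta,a)=\gamma_k\theta_k^d\int_{\mathrm{Gr}_k}\frac{v_0}w\min\Big\{\frac{v_0}\delta,\frac wa\Big\}^ddV.$$

**Lemma B.2.** *Let $\varphi\in C_c(X)$ be a probability density. Let $y\to\infty$, and let $s\ge0$ vary so that each $s-\tau_k\log y$ tends to $+\infty$ or to $-\infty$. Set $\chi_k=1$ in the first case and $\chi_k=0$ in the second. Then*
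$$y^d\int\varphi\cdot(\Psi_a\circ g_s)\,d\mu\to\sum_{k=1}^{d-1}\chi_kK_k(R,\delta,a).$$
*For $\varphi\equiv1$, the same holds for arbitrary $s$, with every $\chi_k=1$.*

*Proof.* Enlarge $C_0$ so that it also bounds $v_0$ for every $k$, and put $u_0=C_0/\delta$. Let $\nu(\Lambda)$ be the number of primitive sublattices of rank between $1$ and $d-1$ with covolume at most $u_0/y$. By (2.2), for large $y$ we have $\nu\ge1$ wherever $\Psi_a\ne0$. Apply (2.3) with $r=u/y$:
$$y^d\int\varphi\cdot(\Psi_a\circ g_s)\,d\mu=\sum_k\gamma_k\int_{\mathrm{Gr}_k}\int_0^{u_0}\Big[\int(\varphi\circ g_{-s})\frac{\Psi_a}\nu\,d\mu_{V,u/y}\Big]d(u^d)\,dV.\tag{B.1}$$
The bracket is bounded by $\|\varphi\|_\infty$, so it suffices to find its limit for almost every $(V,u)$.

Let $a_r$ multiply $V$ by $r^{1/k}$ and $V^\perp$ by $r^{-1/(d-k)}$. If $\Lambda$ has law $\mu_{V,1}$, then $a_r\Lambda$ has law $\mu_{V,r}$. Fix such a $\Lambda$ and let $r=u/y\to0$. We make two observations.

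- The projection of $a_r\Lambda$ to $V^\perp$ is a fixed lattice dilated by $r^{-1/(d-k)}$. So eventually all points of $a_r\Lambda$ in a given bounded set lie in $r^{1/k}(\Lambda\cap V)$. The set $V\cap\Omega((j-1,j])$ is Jordan measurable, because its boundary lies in positive level sets of homogeneous functions. Counting lattice points, or primitive lattice points, gives $rZ_j(a_r\Lambda)\to\theta_kv_j(V)$.

- Let $L\subset a_r\Lambda$ be primitive. Suppose that $L\cap V$ has rank $i$ and that the projection of $L$ to $V^\perp$ has rank $i'$. The covolume of $L$ is at least the product of the covolumes of these two lattices. Hence $\det L\ge c(\Lambda)\,r^{i/k-i'/(d-k)}$ for some $c(\Lambda)>0$. The exponent is smaller than $1$ unless $L=a_r\Lambda\cap V$. Since $u_0/y=(u_0/u)r$, we get $\nu(a_r\Lambda)=1$ eventually.

Thus, for almost every $(V,u)$, the variable $\Psi_a/\nu$ converges in probability to the constant
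$$\frac{v_0}w\,\mathbb 1\big\{u<\theta_k\min\{v_0/\delta,\ w/a\}\big\}.$$
Moreover $\int\varphi\circ g_{-s}\,d\mu_{V,u/y}=\int\varphi\,d\mu_{g_{-s}V,\,r'}$, where $r'\asymp_{V,u}e^{s/\tau_k}/y$ by (2.6). By (2.5), this integral tends to $\chi_k$. Integrating over $u$ in (B.1) completes the proof. ∎

*Proof of Proposition 3.5.* Let $\varphi$ be as in Lemma B.2. Put $\rho_k=1$ if $\varphi\equiv1$, and $\rho_k=(1-\tau_k\ell^{-1}\log y)_+$ otherwise. We show that
$$\frac{y^d}\ell\int\varphi\,\mathbb 1\{S_\ell>y\}\,d\mu=\sum_k\rho_k\kappa_k+o(1).\tag{B.2}$$

Write the integral as $p_*+\sum_{s=1}^\ell p_s$, where
$$p_*=\int\varphi\,\frac{S_\ell^\le}{S_\ell}\,\mathbb 1\{S_\ell>y\}\,d\mu,\qquad p_s=\int\varphi\,\frac{Z_s}{S_\ell}\,\mathbb 1\{Z_s>\delta y,\ S_\ell>y\}\,d\mu .$$
For every $\varepsilon>0$,
$$p_*\le\|\varphi\|_\infty\big(\varepsilon\,\mu(S_\ell>y)+\mu(S_\ell^\le>\varepsilon y)\big).$$
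By Lemma B.1(b) and (c), $\limsup y^dp_*/\ell$ tends to $0$ as $\delta\to0$.

Each $p_s$ is $O(\delta^{-d}y^{-d})$, so we may discard $o(\ell)$ values of $s$. Keep those with $R<s\le\ell-R$ and $|s-\tau_k\log y|\ge\sqrt\ell$ for all $k$. Suppose $Z_s>\delta y$. Outside the event of Lemma B.1(a), shifted to $s$ and with $u=\delta y$, we have
$$W\circ g_s\le S_\ell\le W\circ g_s+\delta y.$$
Therefore
$$\frac1{1+\delta}\int\varphi\cdot(\Psi_1\circ g_s)\,d\mu-\mathcal E\ \le\ p_s\ \le\ \int\varphi\cdot(\Psi_{1-\delta}\circ g_s)\,d\mu+\mathcal E,$$
where $\mathcal E=C\|\varphi\|_\infty(\delta y)^{-d}(e^{-\eta R/2}+o(1))$.

By passing to subsequences, one sees that Lemma B.2 holds uniformly over the retained $s$. The proportion of $s$ with $\chi_k=1$ is $\rho_k+o(1)$. Hence, up to an error $O(\delta^{-d}e^{-\eta R/2})+o(1)$, the quantity $y^d\ell^{-1}\sum_sp_s$ lies between
$$\frac1{1+\delta}\sum_k\rho_kK_k(R,\delta,1)\qquad\text{and}\qquad\sum_k\rho_kK_k(R,\delta,1-\delta).$$

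Let $R\to\infty$ and then $\delta\to0$. By dominated and then monotone convergence, $K_k(R,\delta,1)\to\kappa_k$. For $\varphi\equiv1$, the lower bound and Lemma B.1(c) now show that $\kappa<\infty$. Since $\lim_RK_k(R,\delta,1-\delta)\le(1-\delta)^{-d}\kappa_k$, (B.2) follows. The case $\varphi\equiv1$ is part (i).

For part (ii), use (A.2) with a fixed small $\varepsilon$:
$$S^{c_-}_{\lfloor T\rfloor-2}(g_1h\Lambda_A)\le N(T)\le S^{c_+}_{\lceil T\rceil+2}(g_{-1}h\Lambda_A).$$
The lattices $g_{\pm1}h\Lambda_A$ have densities in $C_c(X)$, so (B.2) applies to both sides. By (2.8), $\kappa_k(c_\pm)\to\kappa_k(c)$ as $\varepsilon\to0$. ∎

## Appendix C. Sums of Independent Blocks

We use two classical facts. Consider a sum $\Sigma_0$ of independent centered variables bounded by $H$, with total variance $s^2$.

- Bernstein's inequality: some partial sum exceeds $t$ in absolute value with probability at most $2\exp(-t^2/(2s^2+2Ht/3))$.
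- Feller's theorem [8]: $\mathbf P(\Sigma_0>xs)\sim\bar\Phi(x)$, uniformly for $x\ge0$ with $(1+x)^3H/s\to0$.

*Proof of Proposition 3.6.* Let $H\ge\sqrt T/\log^6T$. Since $l=T^{o(1)}$ and $d\ge3$, (2.4) gives
$$M\,\mathbf E[\xi_1;\ \xi_1>H]\le T^{o(1)},\qquad \mathbf E[\xi_1^2;\ \xi_1>H]=o(1).\tag{C.1}$$
Part (i) follows from (2.1), (C.1) and Bernstein's inequality.

For part (ii), take $H=y/\log^5T$, and call $\xi_i$ *large* if $\xi_i>H$. By Proposition 3.5(i), the probability $\pi$ of being large satisfies
$$M\pi\le CTy^{-d}\log^{5d}T\le T^{-1/2+o(1)}.$$
Let $\Sigma'$ be a sum of $M$ or $M-1$ independent copies of $\xi_1-\lambda l$, each conditioned on $\xi_1\le H$. By (2.1) and (C.1),
$$|\mathbf E\Sigma'|\le T^{o(1)},\qquad \operatorname{Var}\Sigma'=\sigma^2T\big(1+o(\log^{-2}T)\big).$$
Taking $y=\sqrt T$, Lindeberg's theorem gives the asymptotic normality of $\Sigma'$, and hence of $\Sigma$. For general $y$, Bernstein's inequality gives
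$$\mathbf P(|\Sigma'|>y/2)\le2\exp\big(-c_0\min\{y^2/T,\ \log^5T\}\big).\tag{C.2}$$
Use Feller's theorem for $y\le\sqrt T\log^{3/4}T$, and (C.2) for larger $y$. This yields
$$\mathbf P(\pm\Sigma'>y)=(1+o(1))\,\bar\Phi\big(y/(\sigma\sqrt T)\big)+\text{negligible}.\tag{C.3}$$

*Lower tail.* With $M$ terms in $\Sigma'$, the sum $\Sigma$ stochastically dominates $\Sigma'$. Also, given that no term is large, $\Sigma$ has the law of $\Sigma'$. Hence
$$(1-M\pi)\,\mathbf P(\Sigma'<-y)\le\mathbf P(\Sigma<-y)\le\mathbf P(\Sigma'<-y),$$
and (C.3) applies.

*Upper tail.* Split according to the number of large terms. The case of no large term gives the right side of (C.3). Two or more large terms have probability at most $(M\pi)^2=o(Ty^{-d})$. Exactly one large term contributes
$$(1+o(1))\,M\,\mathbf P\big(\xi_1>H,\ \xi_1>y+\lambda l-\Sigma'\big),\tag{C.4}$$
where $\Sigma'$ has $M-1$ terms and is independent of $\xi_1$.

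If $y\le\sqrt T\log^{1/4}T$, both (C.4) and $\kappa Ty^{-d}$ are at most $T^{-1/2+o(1)}$. They are then of smaller order than the Gaussian term.

Otherwise $\Sigma'/y\to0$ in probability. By Proposition 3.5(i) and bounded convergence, the event $|\Sigma'|\le y/2$ contributes $(1+o(1))\kappa Ty^{-d}$ to (C.4). By (C.2), its complement contributes at most $2M\pi e^{-c_0\sqrt{\log T}}=o(Ty^{-d})$. ∎

## Appendix D. Proof of the Sample Path Large Deviations

**Lemma D.1.** *Let $\xi,\xi'\in\mathbb D$ be nondecreasing, with the same values at $0$ and at $1$. Suppose that $\xi((t-\varepsilon)\vee0)\le\xi'(t)\le\xi((t+\varepsilon)\wedge1)$ for all $t$. Then $d_{M_1}(\xi,\xi')\le\varepsilon$.*

*Proof.* Parametrize both completed graphs by the sum of the two coordinates. Let $(t,z)$ and $(t',z')$ be corresponding points, so that $t+z=t'+z'$. If $t'>t+\varepsilon$, the hypothesis gives $z'\ge z$, which is a contradiction. The case $t'<t-\varepsilon$ is symmetric. Hence $|z-z'|=|t-t'|\le\varepsilon$. ∎

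*Proof of Theorem 3.3.* Let $f\ge0$ be bounded and Lipschitz, with support at distance at least $3\delta>0$ from $\mathbb D_{j-1}$. Indicators of open and closed sets are monotone limits of Lipschitz functions. So it suffices to prove
$$T^{j(d-1)}\,\mathbf Ef(\bar N_T)\to\int f\,d\mathbf C_j<\infty.\tag{D.1}$$
The integral is finite because $f(\xi_{w,\mathbf t})=0$ unless every $w_i$ exceeds $\delta$.

**Step 1: Collapsing periods into jumps.** Regard $(Mb,T]$ as a last period. The *pieces* are the gaps, the blocks and this last period. Put $H=T/\log^3T$. A piece $I$ is *large* if $N(I)>H$, and a period is *marked* if it contains a large piece.

Let $t_iT$ be the right endpoint of period $i$. Let $\hat N_T$ be the line $\lambda t$ plus a jump of size $N(I)/T$ at $t_i$ for each large piece $I$ in period $i$. Define $\hat N_T'$ in the same way, using only large blocks.

By Lemma D.1, $\bar N_T$ is within $b/T$ of the step function that agrees with it at $0,t_1,t_2,\dots$ and is constant in between. Apply Propositions 3.4(i) and 3.6(i), with $t=T/\log T$, to the blocks and to the gaps $\mathcal G_2,\dots,\mathcal G_M$. The two remaining pieces each contribute at most $H$ unless they are large. It follows that, outside an event of negligible probability,
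$$d_{M_1}(\bar N_T,\hat N_T)\le C/\log T.\tag{D.2}$$

**Step 2: Discarding the gaps.** Put $\epsilon_T=TH^{-d}=T^{1-d}\log^{3d}T$. We exclude two further events.

- There are more than $j$ large blocks. By Propositions 3.4(i) and 3.5(i), this has probability $O(\epsilon_T^{j+1})$.
- There are $j$ pairwise non-adjacent marked periods, one of which contains a large piece that is not a block. In Proposition 3.4(ii), a marked period costs $O(bH^{-d})$, by Proposition 3.5(i) with $2c$ in place of $c$. A large gap costs $O(\Delta^{d+1}H^{-d})$, by (2.4). There is only one last period. So this event has probability $O\big(\epsilon_T^j(\Delta^{d+1}/b+b/T)\big)$.

Both bounds are $o(T^{-j(d-1)})$. From now on we work outside these events, and assume (D.2).

Suppose some large piece is not a block. Extend its period to a maximal family of pairwise non-adjacent marked periods. This family has at most $j-1$ members, and every marked period is a member or is adjacent to one. Move each jump to the right endpoint of such a member. By Lemma D.1, both $\hat N_T$ and $\hat N_T'$ are within $b/T$ of $\mathbb D_{j-1}$. Hence $f(\bar N_T)=f(\hat N'_T)=0$ for large $T$.

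Otherwise $\hat N_T=\hat N_T'$. By (D.2), $f(\bar N_T)-f(\hat N_T')=O(1/\log T)$. This difference vanishes unless $j$ blocks have counts above $\delta T$, which has probability $O(T^{-j(d-1)})$. In summary,
$$\mathbf Ef(\bar N_T)=\mathbf Ef(\hat N'_T)+o(T^{-j(d-1)}).$$

**Step 3: The limit.** Fewer than $j$ large blocks give $f(\hat N_T')=0$. So, by Proposition 3.4(i), $\mathbf Ef(\hat N_T')$ equals, up to $o(T^{-j(d-1)})$,
$$\sum_{i_1<\dots<i_j\le M}\int_{(\delta,\infty)^j}f\big(\xi_{w,(t_{i_1},\dots,t_{i_j})}\big)\prod_{a=1}^j\mu\big(S_{\ell_T}/T\in dw_a\big).$$
By Proposition 3.5(i), the measure $T^d\ell_T^{-1}\mu(S_{\ell_T}/T\in\cdot)$ converges weakly on $(\delta,\infty)$ to the measure with density $d\kappa\,w^{-d-1}$. The measure $(\ell_T/T)\sum_{i\le M}\delta_{t_i}$ converges to Lebesgue measure on $[0,1]$. The integrand is bounded, symmetric, and continuous when the jump times are distinct points of $(0,1)$. This proves (D.1). ∎

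## Appendix E. Explicit Constants and a Counterexample

**Example 1 (Explicit Constants).** Consider the full count. For $k=1$, identify $(V,r)$ with the pair $\pm x\in V$ of length $r$. Then $\gamma_1\,dV\,d(r^d)$ is Lebesgue measure on $\mathbb R^d/\pm$ divided by $\zeta(d)$, and $v/r=2(c/F(x))^{1/d}$. The weight $v_0/v$ in (2.7) integrates to $1$ along each $g_t$-orbit. Hence
$$\kappa_1=\frac{\operatorname{vol}\Omega_{2^dc}((0,1])}{2\zeta(d)}=\frac{2^{d-1}\lambda}{\zeta(d)}.$$

Now take $m=2$, $n=1$ and Euclidean norms. For $k=2$, identify $(V,r)$ with its normal vector $\pm(z',z'')$ of length $r$. The measure is again Lebesgue measure divided by $\zeta(3)$. The planar region $\{|x'|^2|x'_1|<1\}$ has area $\mathsf B=\mathrm B(\frac16,\frac12)\approx7.286$. Projecting $V$ to the $x'$-plane therefore gives
$$v/r=\mathsf B\,c^{2/3}\big(|z'|^2|z''|\big)^{-1/3}.$$
The same computation as for $k=1$ yields
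$$\kappa_1=\frac{8\pi c}{\zeta(3)},\qquad \kappa_2=\frac{\pi\,\mathsf B^3c^2}{\zeta(3)},\qquad \tau_1=1,\qquad \tau_2=2.$$

**Example 2 (Unequal Weights).** Let $(a_1,a_2)$ be uniform on $[0,1)^2$. Count the solutions of $|qa_i+p_i|<|q|^{-w_i}$, $i=1,2$, with $1<|q|\le e^T$. Here $w_1+w_2=1$ and $1/2<w_2<1$.

Let $Q\le e^T$ be a positive integer, and suppose $a_2<Q^{-1-w_2}$. Then the second inequality holds with $p_2=0$ for all $1\le q\le Q$. By the pigeonhole principle, at least $Q^{w_2}/2-1$ of these $q$ also solve the first.

Consequently, for $y=T^K$ with $K>1$, an excess of $y$ has probability at least $c_0\,y^{-1-1/w_2}$. Since $1+1/w_2<3$, this is of larger order than $Ty^{-3}$ when $K$ is large.

## Appendix F. Theorem Tree

- Theorem 3.1 and Corollary 3.2
  - Proposition 3.4
    - Lemma A.2
      - Lemma A.1
  - Proposition 3.5
    - Lemma B.1 (uses Lemma A.2)
    - Lemma B.2
    - Comparison (A.2)
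  - Proposition 3.6 (uses Proposition 3.5)
- Theorem 3.3
  - Propositions 3.4, 3.5 and 3.6
  - Lemma D.1
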